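\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\newtheorem{const}[thm]{Construction}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\bG}{\overline\Gamma}

\begin{document}

\title{Hyperbolicity and cubulation of groups presented by powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $n_0$ such that raising the relators of any finite aspherical presentation to powers $\geq n_0$ gives a hyperbolic, virtually special group. The same holds for every finitely presented group without involutions whose relators are $n$-th powers, where $n\geq n_0$ is odd. The first statement fails for squares, and the second fails if involutions are allowed.
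\end{abstract}

\maketitle

\section{Introduction}

For $n\geq2$, the group $\langle S\mid w^n\rangle$ is word-hyperbolic by Newman \cite{New} and virtually special by Wise \cite{Wis21}. Neither theorem asks $n$ to be large compared with $w$. The usual substitute for several relators is small-cancellation theory. If no two of the words $w_i$ have conjugate nontrivial powers, then $\langle S\mid w_1^{n_1},\ldots,w_s^{n_s}\rangle$ is hyperbolic and cubulated for large $n_i$ \cite{Wis04}, but how large depends on the words.

We remove this dependence. In the three theorems below, $n_0$ is a single absolute constant and $S$ is any finite set. A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{thm}\label{thm:odd}
Let $n\geq n_0$ be odd, let $w_1,\ldots,w_s$ be arbitrary words, and let $G=\langle S\mid w_1^n,\ldots,w_s^n\rangle$. If $G$ has no involution, then $G$ is word-hyperbolic and cubulated. In general, the largest quotient of $G$ without involutions is word-hyperbolic and cubulated.
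\end{thm}

With unequal exponents one must assume that the $w_i$ do not collapse, since the relators $w^n$ and $w^{n+1}$ together amount to the relator $w$.

\begin{thm}\label{thm:mixed}
Let $G=\langle S\mid w_1^{n_1},\ldots,w_s^{n_s}\rangle$, and suppose each $w_i$ has order at least $n_0$ in $G$. Then either $G$ contains a finite dihedral group of order at least $2n_0$, or $G$ is word-hyperbolic and cubulated.
\end{thm}

Our motivation was a problem of Gaster and Wise. Let $X$ be a 2-complex whose 2-cells are attached along paths $w_i$. Its \emph{branched complex} $\dot X$ has the same 1-skeleton, and has 2-cells attached along $w_i^{n_i}$, where $n_i\geq2$. Let $\breve X$ be the universal cover of $\dot X$, with 2-cells that have the same boundary cycle identified. For compact $X$, they prove that $\pi_1\dot X$ is hyperbolic when $X$ is bicollapsible, and cubulated when $X$ is 3-collapsing. They ask whether asphericity of $X$ already makes $\dot X$ atoroidal, aspherical, or hyperbolic \cite[Problem~7.5]{GW}.

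\begin{thm}\label{thm:aspherical}
Let $X$ be a compact aspherical 2-complex, and suppose each $n_i\geq n_0$. Then $\breve X$ is contractible, and $\pi_1\dot X$ is word-hyperbolic and cubulated.
\end{thm}

There is no parity condition here. By Agol's theorem \cite{Ago}, the cubulated groups in all three theorems are virtually special, and so they are linear and residually finite. Hyperbolicity alone would not give this \cite{OAI}.

The exceptions in these statements are needed. In particular, the questions of Gaster and Wise on atoroidality and hyperbolicity have a negative answer for squares.

\begin{thm}\label{thm:examples}
\begin{enumerate}
\item There is a compact contractible 2-complex $X$ such that $\pi_1\dot X$ contains $\Z^2$ when each $n_i=2$.
\item For each odd $n\geq7$, some group $\langle S\mid w_1^n,\ldots,w_s^n\rangle$, in which each $w_i$ has order $n$, contains $\Z^2$.
\end{enumerate}
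\end{thm}

We do not compute $n_0$, and the exponents between $2$ and $n_0$ remain open.

Earlier results with exponents independent of the words reach much smaller exponents, under special hypotheses on the relators. Besides \cite{GW}, see \cite{HrW01,LW} for staggered presentations, \cite{KL,Stu,GMW} for one-relator products, and \cite{TS} for a criterion extending bislim structures. Walls in certain Burnside groups were found by Osajda \cite{Osa}.

Our proof of hyperbolicity adapts the iterated small-cancellation theory developed for the Burnside problem \cite{NA,Ols}, in the geometric form due to Delzant--Gromov and Coulon \cite{DG,Cou}. One kills the short relators, cones off, rescales, and repeats. For a single step we use the spinning families of \cite{CMM,CM} and the lifting method of \cite{DHS,CM,ABMNR}.

The main work is to carry walls through arbitrarily many steps with no loss in the constants. As in cubical small-cancellation theory \cite{Wis21}, a new wall is a tree of old walls joined across the new relators. The danger is that a later relator may run along this wall for many periods. We prevent this by making the joins in two different ways, according to a 2-coloring of the new relators. Decorating walls by an invariant family of colorings recalls \cite{Ago}, but here the number of colors must not depend on the group. The coloring is constructed in \S\ref{sec:color}.

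\section{Tame actions}

\begin{defn}
Let $G=\langle S\mid u_1^{n_1},\ldots,u_s^{n_s}\rangle$, where $u_i$ has order $n_i$ in $G$. Form a complex $\mathcal K$ from the Cayley graph by attaching one 2-cell for each coset $g\langle u_i\rangle$, along the path at $g$ labelled $u_i^{n_i}$. The presentation is \emph{orbi-aspherical} if $\mathcal K$ is contractible.
\end{defn}

\begin{lem}\label{lem:finite}
For an orbi-aspherical presentation, each nontrivial finite subgroup of $G$ stabilizes a unique 2-cell of $\mathcal K$. Hence its normalizer is conjugate into some $\langle u_i\rangle$, and each infinite virtually cyclic subgroup of $G$ is cyclic or dihedral.
\end{lem}

\begin{proof}
The action on $\mathcal K$ is free away from the centers of 2-cells. So restriction $H^q(G;-)\to\prod_iH^q(\langle u_i\rangle;-)$ is an isomorphism for $q\geq3$. A theorem of Serre \cite{Hue} says that each nontrivial finite subgroup then fixes a unique point of $\bigsqcup_iG/\langle u_i\rangle$.
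\end{proof}

Our graphs are connected metric graphs whose edges have length at most $1$. We write $|g|$ for stable translation length, and $\pi_Y$ for closest point projection to $Y$. Let $g$ be loxodromic in a proper cocompact action on a locally finite hyperbolic graph. Then $Y_g$ denotes the union of the geodesics joining its two fixed points, $\pi_g=\pi_{Y_g}$, and $E(g)$ is the maximal virtually cyclic subgroup containing $g$.

\begin{conv}
$O(1)$ denotes a quantity bounded by an absolute constant, and $O_\theta(1)$ one bounded in terms of $\theta$. The words \emph{near} and \emph{runs along} refer to distance $O(1)$.
\end{conv}

We use the following standard facts when the constants of hyperbolicity, and of quasiconvexity of $Y$ and $Y'$, are absolute.
\begin{enumerate}
\item[(H1)] If $\pi_Y(x)$ and $\pi_Y(y)$ are far apart, then $[x,y]$ passes near both and runs along $Y$ between them.
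\item[(H2)] If $\pi_{Y'}(x)$ is far from $\pi_{Y'}(Y)$, then $\pi_Y(x)$ is near $\pi_Y(Y')$.
\item[(H3)] Suppose an isometry moves the ends of a geodesic by at most $t$. Up to an error $O(1)$, it acts as a translation of length at most $t$ on the points at distance at least $2t+O(1)$ from the ends. A loxodromic $g$ moves each point of $Y_g$ by $|g|+O(1)$.
\end{enumerate}

\begin{defn}
Let $G$ have a finite orbi-aspherical presentation. A proper cocompact action of $G$ on a locally finite graph $\Gamma$ is \emph{$M$-tame} if $\Gamma$ is $M$-hyperbolic and the following holds for all $t\geq0$:
\begin{enumerate}
\item[$(\star)$] If $g,h\in G$ move each of two vertices $x,y$ by at most $t$, and $d(x,y)\geq100t+M$, then $\langle g,h\rangle$ is virtually cyclic.
\end{enumerate}
\end{defn}

Dividing the metric by $M\geq1$ turns an $M$-tame action into a $1$-tame one.

A \emph{wall} is a nonempty set $W$ of edges that each closed path traverses an even number of times. It divides the vertices into two sides. It \emph{crosses} a bi-infinite geodesic $\gamma$ if $d(\gamma(t),W)\to\infty$ as $t\to\pm\infty$, and $\gamma$ has an odd number of edges in $W$. In the next definition, $m$ is an absolute integer that is fixed in \S\ref{sec:color}.

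\begin{defn}
$\Gamma$ has \emph{enough walls} if for each $L$ there is a $G$-invariant set $\W$ of walls such that:
\begin{enumerate}
\item[(W1)] Each edge lies in finitely many walls, and each wall is $1$-quasiconvex.
\item[(W2)] Each bi-infinite geodesic is crossed by a wall.
\item[(W3)] $\diam\pi_v(W)\leq m|v|+1$ for each $W\in\W$ and each loxodromic $v$ with $|v|\leq L$.
\end{enumerate}
\end{defn}

The action of a free group on its Cayley tree is $1$-tame, and the single edges provide enough walls.

\begin{lem}\label{lem:cubulated}
If $G$ acts tamely on a graph with enough walls, then $G$ is hyperbolic and cubulated, and its quasiconvex subgroups are separable.
\end{lem}

\begin{proof}
By (W1) there are finitely many orbits of walls, and each wall has a cocompact, quasiconvex stabilizer. So $G$ acts cocompactly on the dual cube complex \cite{Sag,HrW14}. Let $g$ have infinite order, and let $W$ cross a geodesic in $Y_g$. The translates $g^iW$ show that the number of walls separating $x$ from $g^jx$ tends to infinity. Hence cube stabilizers are torsion subgroups, and are finite since $G$ is hyperbolic. Separability follows from \cite{Ago,HaW}.
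\end{proof}

\begin{defn}
A \emph{relator family} is a conjugation-invariant set $\R$ of loxodromic elements, with conjugation-invariant exponents $n(r)$, such that each $r\in\R$ satisfies
\[E(r)=\langle r\rangle,\qquad r^{-1}\notin\R,\qquad |r|\leq1,\qquad n(r)|r|\geq T.\]
Here $T$ is the constant of the next theorem.
\end{defn}

A relator family consists of finitely many conjugacy classes. The following induction step is proved in \S\S\ref{sec:cone}--\ref{sec:walls}.

\begin{thm}\label{thm:step}
There are absolute constants $T$ and $\epsilon\in(0,1)$ with the following property. Let $G$ act $1$-tamely on $\Gamma$, let $\R$ be a relator family, and let $\bar G=G/\langle r^{n(r)}:r\in\R\rangle$. Then:
\begin{enumerate}
\item Adding one relator $r^{n(r)}$ for each conjugacy class in $\R$ gives an orbi-aspherical presentation of $\bar G$.
\item $\bar G$ acts $1$-tamely on a graph $\Gamma'$, and $|\bar g|\leq|g|/2$ for each $g\in G$.
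\item Each loxodromic $\bar g\in\bar G$ with $|\bar g|<\epsilon$ has a lift $g\in G$ with $|g|\leq1$.
\item If $\Gamma$ has enough walls then so does $\Gamma'$.
\end{enumerate}
\end{thm}

The constant $T$ is chosen last. None of the other constants below depends on it.

\section{Cones and angles}\label{sec:cone}

Fix $G,\Gamma,\R$ as in Theorem~\ref{thm:step}, and let $H$ be the kernel of $G\to\bar G$. For distinct $r,r'\in\R$ we have $\diam\pi_r(Y_{r'})=O(1)$. Otherwise $r$ and $r'$ would move a long segment by $O(1)$, and $(\star)$ would give $r'\in E(r)$, hence $r'=r^{\pm1}$.

\begin{const}
Form $\hG$ from $\Gamma$ by adding an \emph{apex} $c_r$ for each $r\in\R$, joined by an edge of length $1$ to each vertex of $Y_r$. The vertices of $\Gamma$ are \emph{ordinary}. Let $\bG=H\backslash\hG$. The metrics of $\Gamma,\hG,\bG$ are $d,\hat d,\bar d$. Put $\pi_r(c_{r'})=\pi_r(Y_{r'})$, and for vertices $x,y\neq c_r$ put $d_r(x,y)=\diam(\pi_r(x)\cup\pi_r(y))$.
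\end{const}

The functions $d_r$, together with the zero function at each ordinary vertex, satisfy the projection complex axioms with an absolute constant. The groups $\langle r^{n(r)}\rangle$, together with the trivial group at each ordinary vertex, form a $T$-spinning family. We may therefore apply \cite[Thm~1.6]{CMM} and \cite[Prop~3.2]{CM}, as is done for cone-offs in \cite{ABMNR}. The lower bound they require on $T$ depends only on the projection constant; see also \cite{BDDKPS}. They give:

\begin{prop}\label{prop:spin}
\begin{enumerate}
\item $H$ is freely generated by elements $r^{n(r)}$, with one $r$ from each $H$-conjugacy class in $\R$.
\item There is a \emph{complexity} function from $H$ to a well-ordered set with the following property. If $x$ is a vertex of $\hG$, and $h\in H$ has $hx\neq x$, then there are $r\in\R$ and $h_r\in\langle r^{n(r)}\rangle$ such that $h_rh$ has smaller complexity than $h$, and either $c_r\in\{x,hx\}$ or $d_r(x,hx)>T/10$.
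\end{enumerate}
\end{prop}

In particular $H$ acts freely on $\Gamma$, and $H\cap\langle r\rangle=\langle r^{n(r)}\rangle$. The graph $\bG$ is locally finite, and $\bar G$ acts on it properly and cocompactly.

\begin{proof}[Proof of Theorem~\ref{thm:step}(1)]
The free group $H$ acts freely on $\mathcal K$, so $H\backslash\mathcal K$ is homotopy equivalent to a bouquet of circles. The $H$-classes of conjugates of $r$ correspond to the cosets in $\bar G/\langle\bar r\rangle$. Thus the complex of $\bar G$ is obtained from $H\backslash\mathcal K$ by attaching one disk along each element of a basis of $H$. It is contractible.
\end{proof}

The \emph{angle} between two edges of $\hG$ at an apex is the $d$-distance between their other endpoints. In $\bG$ it is the least angle between lifts of the two edges at a common apex. Angles satisfy the triangle inequality. Each geodesic of $\bG$ lifts to a geodesic of $\hG$ with the same angles. In either graph, let $\angle_c(x,y)$ be the supremum of the angles between geodesics from $c$ to $x$ and from $c$ to $y$.

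\begin{lem}\label{lem:bgi}
There is an absolute constant $C$ such that $\hG$ and $\bG$ are $C$-hyperbolic, and in both graphs, if $\angle_c(x,y)>C$ then each geodesic from $x$ to $y$ contains $c$. In $\hG$ we have $\angle_{c_r}(x,y)=d_r(x,y)+O(1)$.
\end{lem}

\begin{proof}
By \cite[Prop~2.6]{KR}, the graph $\hG$ is uniformly hyperbolic, and geodesics of $\Gamma$ and $\hG$ with the same ends are uniformly close in $\hG$. Let $\gamma$ be a geodesic of $\hG$ avoiding $c_r$. Its part between the first and last visits to a ball of suitable absolute radius about $c_r$ has bounded length, hence bounded projection to $Y_r$. The remaining parts have bounded projection by (H1), as the corresponding geodesics of $\Gamma$ stay away from $Y_r$. Applying this bound to a geodesic from $c_r$ with its first edge removed gives the last assertion. This proves the lemma for $\hG$.

The statements for $\bG$ follow once geodesic triangles lift. Lift a triangle to a path of three geodesics from $x$ to $hx$, with $h\in H$ of least complexity. If $hx\neq x$, the apex $c_r$ given by Proposition~\ref{prop:spin} lies on this path, since otherwise $d_r(x,hx)=O(1)$. Applying $h_r$ to the part after $c_r$ gives a lift ending at $h_rhx$, a contradiction.
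\end{proof}

We will often use this consequence, in either graph.
\begin{enumerate}
\item[(P)] Let $\gamma,\gamma'$ be geodesics whose corresponding ends are within $t$. If $\gamma$ has angle $a>3C$ at an apex $c$ farther than $t$ from its ends, then $\gamma'$ contains $c$, with an angle within $2C$ of $a$.
\end{enumerate}
The same holds for bi-infinite geodesics with the same ends. Call an angle \emph{large} if it exceeds $100C$.

\begin{lem}\label{lem:commute}
In $\hG$ or $\bG$, suppose $g$ and $h$ move the ends of a geodesic $\gamma$ by at most $t$. If $\gamma$ has large angles at two apexes farther than $3t$ from its ends, then $gh=hg$.
\end{lem}

\begin{proof}
Let $c$ be one of these apexes. By (P), the apexes $gc,hc,ghc,hgc$ lie on $\gamma$, with angles greater than $90C$. Let $y$ be the terminal point of $\gamma$. If $hc$ lies after $c$, then $\angle_{gc}(ghc,gy)\leq C$. Also $\angle_{gc}(gy,y)\leq C$, so $ghc$ lies after $gc$. The same holds with ``before''. Thus the signed distance along $\gamma$ from $gc$ to $ghc$ equals that from $c$ to $hc$. Exchanging $g$ and $h$, we find that $ghc=hgc$.

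So $g^{-1}h^{-1}gh$ fixes two apexes. Distinct apexes have stabilizers with trivial intersection. In $G$ this is because the sets $Y_r$ have distinct ends, and in $\bar G$ it follows from Lemma~\ref{lem:finite}.
\end{proof}

A set of vertices of $\hG$ is \emph{$\theta$-small} if $\angle_c(x,y)\leq\theta$ for all $x,y$ in it and all apexes $c\neq x,y$. A geodesic whose angles are at most $\theta$ is $O_\theta(1)$-small. With a controlled change of $\theta$, a small set stays small when we add the vertices at bounded $d$-distance from its ordinary vertices, or the apexes adjacent to them. The same holds for the union of two small sets that have ordinary vertices at bounded $d$-distance.

We only use finitely many values of $\theta$, all absolute. So in the next three lemmas we assume that $T$ is large in terms of $\theta$.

\begin{lem}\label{lem:small}
A geodesic of $\hG$ with angles at most $\theta$ maps to a geodesic of $\bG$ with the same angles. Its ordinary vertices lie at $d$-Hausdorff distance $O_\theta(1)$ from a geodesic of $\Gamma$. A $\theta$-small set embeds isometrically in $\bG$, and $\hat d\leq d\leq O_\theta(1)\hat d$ on its ordinary vertices.
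\end{lem}

\begin{proof}
Replacing each passage through an apex by a geodesic of $\Gamma$ gives the comparison of $d$ and $\hat d$. Stability of quasigeodesics gives the second assertion.

Let $x,y$ be the ends of a geodesic with angles at most $\theta$. We may assume they are ordinary, since at an apex the geodesic can be prolonged by an edge making an angle of about $10C$. Choose $h\in H$ of least complexity with $\hat d(x,hy)=\bar d(\bar x,\bar y)$. If $hy\neq y$, Proposition~\ref{prop:spin} gives $r$ with $d_r(y,hy)>T/10$. Then $c_r$ lies on a geodesic from $x$ to $hy$, so $\hat d(x,h_rhy)\leq\hat d(x,hy)$, a contradiction. Hence $\hat d(x,y)=\bar d(\bar x,\bar y)$. Finally, angles less than $T/2$ are unchanged in $\bG$.
\end{proof}

\begin{lem}\label{lem:parallel}
Let $\gamma,\gamma'$ be geodesics of $\hG$, possibly infinite, with angles at most $\theta$. Suppose $\bar\gamma$ lies in the $\theta$-neighborhood of $\bar\gamma'$, and has length at least $100(\theta+1)$. Then for some $h\in H$, all ordinary vertices of $\gamma$ are within $d$-distance $O_\theta(1)$ of $h\gamma'$.
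\end{lem}

\begin{proof}
Let $x\in\gamma$ be ordinary, and choose an ordinary $y\in\gamma$ with $\hat d(x,y)\geq10(\theta+1)$. Choose ordinary $x',y'\in\gamma'$ whose images are within $\theta+1$ of $\bar x,\bar y$. An apex $c$ on $[\bar x,\bar x']$ is not on $[\bar y,\bar y']$. So
\[\angle_c(\bar x,\bar x')\leq\angle_c(\bar x,\bar y)+C+\angle_c(\bar y',\bar x')=O_\theta(1).\]
Lifting $[\bar x,\bar x']$ with the same angles gives $h_x\in H$ with $d(x,h_xx')=O_\theta(1)$. For ordinary $x,z\in\gamma$, the set $\gamma\cup h_x\gamma'\cup h_z\gamma'$ is $O_\theta(1)$-small, so it injects into $\bG$. Hence $h_x=h_z$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\bar g\in\bar G$ be loxodromic, and let $\bar\alpha\subset Y_{\bar g}$ be a bi-infinite geodesic with angles at most $\theta$. Let $\alpha$ be a lift with the same angles. Then $\bar g$ has a lift $g$ such that $Y_g$ is at $d$-Hausdorff distance $O_\theta(1)$ from the ordinary vertices of $\alpha$. Moreover $\hat d(x,g^jx)=\bar d(\bar x,\bar g^j\bar x)$ for all vertices $x\in\alpha$ and all $j$, and $|g|\leq O_\theta(1)|\bar g|$.
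\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:parallel} to $\alpha$ and its translate by any lift of $\bar g$. We obtain a lift $g$ preserving the pair of ends of $\alpha$ in $\partial\Gamma$. It has infinite order, so these are its fixed points. All the $g^j\alpha$ are then uniformly close to $Y_g$, so their union is $O_\theta(1)$-small. Now use Lemma~\ref{lem:small}.
\end{proof}

\begin{lem}\label{lem:tame}
The action of $\bar G$ on $\bG$ is $M$-tame for an absolute constant $M$.
\end{lem}

\begin{proof}
Let $g,h\in\bar G$ move the ends of a geodesic of length at least $100t+M$ by at most $t$. We may assume $a=[g,h]\neq1$. By Lemma~\ref{lem:commute}, the middle half of the geodesic contains a segment $\bar\sigma$ of length at least $M/5$ with no large angle. Lift it to $\sigma$ with the same angles.

Some $b\in\{a,\ agag^{-1},\ ahah^{-1}\}$ has $b^2\neq1$. Otherwise, as finite subgroups are cyclic, $a$ would be an involution centralized by $g$ and $h$, and these would commute by Lemma~\ref{lem:finite}.

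The elements $b$, $gbg^{-1}$, $hbh^{-1}$ are words of length at most $12$ in $g,h$ with zero exponent sums. By (H3) they move each point of $\bar\sigma$ by $O(1)$. By Lemma~\ref{lem:parallel}, each has a lift $f$ for which $\sigma\cup f\sigma$ is $O(1)$-small. By Lemma~\ref{lem:small}, these lifts move the ordinary vertices of $\sigma$ by $O(1)$ in $\Gamma$. For large $M$, condition $(\star)$ in $\Gamma$ shows that $\langle b,gbg^{-1}\rangle$ and $\langle b,hbh^{-1}\rangle$ are virtually cyclic.

Since $b^2\neq1$, Lemma~\ref{lem:finite} and hyperbolicity show that $b$ lies in a unique maximal virtually cyclic subgroup of $\bar G$, which is its own normalizer. Both $g$ and $h$ normalize this subgroup, so they lie in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}(2) and (3)]
Let $\Gamma'$ be $\bG$ with its metric divided by $M\geq2$. We will enlarge $M$ in \S\ref{sec:walls}, keeping it absolute. This gives (2).

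Let $\bar g$ be loxodromic, with translation length less than $2$ in $\bG$. A bi-infinite geodesic in $Y_{\bar g}$ has no large angle. Indeed, if it had one at $c$, it would contain all the apexes $\bar g^jc$ by (P), and these are pairwise at distance at least $2$. So Lemma~\ref{lem:lift} applies with $\theta=100C$, and (3) holds for sufficiently small $\epsilon$.
\end{proof}

\section{Colorings}\label{sec:color}

For loxodromic $u\in G$ and $r\in\R$, put $a_u(r)=\diam\pi_r(Y_u)$. Fix $L$, and fix $\theta$ larger than a suitable absolute constant. Let $\U$ be the set of loxodromic $u\in G$ such that $u$ is not a proper power, $u^{\pm1}\notin\R$, $|u|\leq L$, and $a_u(r)\geq\theta$ for some $r$. It consists of finitely many conjugacy classes. The constants $O(1)$ in this section do not depend on $L$ or $\theta$.

\begin{prop}\label{prop:color}
There is an absolute integer $k$ with the following property. Suppose quasiconvex subgroups of $G$ are separable. Then there is a finite nonempty $G$-invariant set $\Omega$ of maps $\R\to\{1,2\}$ such that for each $u\in\U$ there are $r,r'\in\R$ with:
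\begin{enumerate}
\item $a_u(r)\geq\theta-O(1)$ and $a_u(r')=a_u(r)+O(1)$.
\item $\diam\pi_u(Y_r\cup Y_{r'})\leq(k+2)|u|+O(1)$.
\item $\omega(r)\neq\omega(r')$ for each $\omega\in\Omega$.
\end{enumerate}
\end{prop}

We set $m=k+3$. To prove the proposition, we join certain pairs of apexes that are $k$ periods apart, and show that the resulting graph is a forest. Until the final proof in this section, distances and projections are taken in $\hG$ unless they involve the sets $Y_r$ and $Y_u$. The integer $k$ is large, and the implied constants do not depend on it.

Let $u\in\U$, choose $r$ with $a_u(r)\geq\theta$, and let $c=c_r$. The sets $\pi_u(u^jY_r)$ are coarsely intervals, with bounded overlaps. So for $j>0$, the sets $\pi_r(u^{\pm j}Y_r)$ are near the projections of the two ends of $Y_u$. Hence $\angle_c(u^{-i}c,u^jc)$ is large for all $i,j>0$, and the $\langle u\rangle$-translates of a geodesic $[c,uc]$ form a geodesic $\Lambda$. Its \emph{period} is $\hat d(c,uc)\geq2$, and its \emph{marks} are the apexes $u^jc$. Its angle at any apex $c_{r'}$ is $a_u(r')+O(1)$, where the angle is zero if $c_{r'}\notin\Lambda$.

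Choose one such geodesic for each conjugacy class of pairs $\{u,u^{-1}\}$ in $\U$, and call their $G$-translates \emph{lines}. Two lines are \emph{parallel} if they belong to the same pair. Parallel lines are near each other and have the same period. The \emph{run} of $\Lambda'$ on a nonparallel line $\Lambda$ is the smallest interval containing $\pi_\Lambda(\Lambda')$. The period of this run means the period of $\Lambda'$. By Lemma~\ref{lem:commute}, if the lines have periods $p$ and $q$, then
\begin{equation}\label{eq:overlap}
\text{the run has length at most }B(p+q),
\end{equation}
where $B$ is absolute.

Define \emph{thin} lines by induction on the period. A line $\Lambda$ is thin if, for each thin line of smaller period $q$, its run on $\Lambda$ has length at most $1.1kq$. By \eqref{eq:overlap} this bound then holds for every thin line not parallel to $\Lambda$, of any period $q$. From now on we only consider runs of thin lines.

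An apex $e$ on a thin line $\Lambda$ is \emph{good} if each run on $\Lambda$ of period $q$ that comes within $kq/1000$ of $e$ lies entirely within $3kq/4$ of $e$.

\begin{lem}\label{lem:good}
Each thin line $\Lambda$ has a good apex at which its angle is at least $\theta-O(1)$.
\end{lem}

\begin{proof}
Call a run of period $q$ \emph{long} if its length is at least $kq/2$. Only long runs can violate goodness. If there are none, take a mark of $\Lambda$.

Otherwise let $R_1$ be a long run of greatest period. Given a long run $R_a$ of period $q_a$, choose a mark $e_a$ of its line within $O(q_a)$ of the midpoint of $R_a$. By (P), $e_a$ lies on $\Lambda$ with angle at least $\theta-O(1)$. Among the long runs of period $q<q_a$ that come within $kq/10$ of $e_a$, let $R_{a+1}$ be one of greatest period. Stop when there is none, and let $e$ be the last $e_a$.

The runs $R_a$ and $R_{a+1}$ overlap in length at least $kq_{a+1}/10$. So $kq_{a+1}=O(q_a)$ by \eqref{eq:overlap}. Since $\hat d(e_a,e_{a+1})\leq kq_{a+1}$, we get
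\[\hat d(e,e_a)\leq2kq_{a+1}=O(q_a).\]
Therefore each $R_a$ contains the interval of radius $kq_a/5$ about $e$, and lies within $0.6kq_a$ of $e$.

Let $R$ be a long run of period $q$ within $kq/1000$ of $e$. Let $a$ be the last index with $q_a\geq q$. If $q_a=q$, put $b=a$. Otherwise $R$ was not a candidate for $R_{a+1}$, so $\hat d(R,e_a)>kq/10$. Then $\hat d(e,e_a)\geq kq/20$, so $R_{a+1}$ exists and $q_{a+1}\geq q/40$. In this case put $b=a+1$.

In both cases $q/40\leq q_b\leq q$, so $R$ overlaps $R_b$ in length at least $kq/250$. By \eqref{eq:overlap} their lines are parallel. So $R$ is near $R_b$, and lies within $3kq/4$ of $e$.
\end{proof}

\begin{const}[Chords]
From each orbit of thin lines choose a line $\Lambda$, belonging to $u$, and an apex $e$ as in Lemma~\ref{lem:good}. The pair $g\{e,u^ke\}$ is a \emph{chord} on the line $g\Lambda$. Both of its ends are good on that line. Let $\Delta$ be the graph whose vertices are the apexes and whose edges are the chords.
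\end{const}

A line or chord of period $p$ has \emph{rank} $\lfloor\log_2p\rfloor$. The rank of a path in $\Delta$ is the greatest rank of its chords. A reduced path divides into \emph{strides}, which are the maximal subpaths whose chords have parallel lines. A stride has vertices $x,u^kx,u^{2k}x,\ldots$, so these are good apexes of a single line.

\begin{lem}\label{lem:diverge}
There is an absolute $B'$ with the following property. Let $e$ be a good apex on a thin line $\Lambda$ of rank $j$. Consider a nontrivial reduced path in $\Delta$ from $e$ to $z$, of rank $i\leq j$, whose first stride is not parallel to $\Lambda$. Then
\[\textup{(a)}\quad \hat d(z,\Lambda)\geq\frac{k2^i}{10},\qquad\qquad
\textup{(b)}\quad \hat d(e,\pi_\Lambda z)\leq B'\sum_{0\leq l\leq i}\min(k2^l,2^j).\]
\end{lem}

The right side of (b) is at most $2B'k2^i$. It is also at most $K2^j$, where $K=B'(\log_2k+3)$. What matters below is that $K/k\to0$.

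\begin{proof}
We induct on the number of strides. Let the first stride of rank $i$ go from $x$ to $y$ on a line $\Lambda'$ of period $q$. The subpath from $e$ to $x$ is trivial or has rank $i'<i$. In either case $\Lambda'$ is not parallel to $\Lambda$, by hypothesis or by (a) for that subpath. Let $R$ be the run of $\Lambda'$ on $\Lambda$, and let $J$ be the run of $\Lambda$ on $\Lambda'$.

Apply (b), with the line $\Lambda'$, to the subpaths from $x$ back to $e$ and from $y$ to $z$. This gives
\begin{equation}\label{eq:ends}
\hat d(x,\pi_{\Lambda'}e)\leq Kq,\qquad \hat d(y,\pi_{\Lambda'}z)\leq Kq.
\end{equation}

We claim that $J$ lies within $4kq/5$ of $x$. As $J$ contains $\pi_{\Lambda'}e$, this is clear if $J$ has length at most $kq/2$. Otherwise $J$ and $R$ are at Hausdorff distance $O(1)$, so $\hat d(x,R)=O(Kq)$. If $x\neq e$, then (a) for the subpath from $e$ to $x$ gives $k2^{i'}=O(Kq)$, and then (b) gives $\hat d(e,\pi_\Lambda x)=O(Kq)$. In any case $\hat d(e,x)=O(Kq)$, and so $R$ comes within $kq/1000$ of $e$. Since $e$ is good, $R$ lies within $3kq/4$ of $e$. The claim follows.

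Now $\hat d(x,y)\geq kq$. By the claim and \eqref{eq:ends}, $\pi_{\Lambda'}z$ is at distance at least $kq/5-Kq$ from $J$. Then (H1) gives (a), and (H2) shows that $\pi_\Lambda z$ is near $R$. The interval $R$ contains $\pi_\Lambda x$. By thinness and \eqref{eq:overlap}, its length is $O(\min(k2^i,2^j))$. Adding this to (b) for the subpath from $e$ to $x$ proves (b), for a suitable absolute $B'$.
\end{proof}

\begin{lem}\label{lem:forest}
$\Delta$ is a forest, and the stabilizer of each component is quasiconvex in $G$.
\end{lem}

\begin{proof}
We show by induction on $i$ that a reduced path of rank $i$ with $l$ chords has ends at distance at least $\lambda_il$, for some $\lambda_i>0$. These constants need not be absolute.

For each chord $\{x,u^kx\}$ of rank $i$ in the path, take the apex $u^{\lfloor k/2\rfloor}x$. Call these apexes $z_1,\ldots,z_N$ in order, and let $z_0,z_{N+1}$ be the ends of the path. Let $\Lambda$ be the line of the chord of $z_a$, and let $q$ be its period. By Lemma~\ref{lem:diverge}(b), the vertices of the path before and after this chord project to opposite sides of $z_a$ in $\Lambda$, at distance at least $kq/3$. The same holds for the earlier and later $z_b$, up to $O(1)$, since they lie on geodesics between such vertices. As $\Lambda$ has a large angle at $z_a$, (H1) and (P) show that each geodesic from an earlier $z_b$ to a later one contains $z_a$. So
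\[\hat d(z_0,z_{N+1})=\sum_a\hat d(z_a,z_{a+1}).\]
If $l_a$ chords of lower rank lie between $z_a$ and $z_{a+1}$, the corresponding term is at least $\max(2,\lambda_{i-1}l_a-k2^{i+2})$. This completes the induction.

There are finitely many ranks. So $\Delta$ is a forest, and each component is quasi-isometrically embedded in $\hG$. The stabilizer $Q$ of a component acts cocompactly on it with cyclic vertex stabilizers, so $Q$ is finitely generated. The graph $\hG$ is a fine hyperbolic graph exhibiting $G$ as hyperbolic relative to the groups $\langle r\rangle$. Replacing chords by geodesics gives a connected, $Q$-cocompact, quasi-isometrically embedded subgraph. Thus $Q$ is relatively quasiconvex \cite{MW}. As the peripheral subgroups are cyclic, $Q$ is undistorted \cite[Thm~1.4]{Hru}, and so quasiconvex.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:color}]
Let $Q$ be the stabilizer of a component of $\Delta$, and let $Q^+$ be the subgroup of index at most two that preserves each side of its bipartition. Then $Q^+$ is separable, and there are finitely many orbits of components. So some finite index normal subgroup $G'\leq G$ has $G'\cap Q\subset Q^+$ for every component. Hence $\Delta$ has a $G'$-invariant proper 2-coloring. Let $\Omega$ be its $G$-orbit.

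Let $u\in\U$ have a line $\Lambda$ of period $p$. If $\Lambda$ is thin, let $\{c_r,c_{r'}\}$ be a chord on it. Otherwise a thin line of period $q<p$ has a run on $\Lambda$ longer than $1.1kq$. Choose a chord $\{c_r,c_{r'}\}$ on that line with both ends deep inside the run. By (P) its ends lie on $\Lambda$, with nearly the same angles. In both cases (1) and (3) hold, and we may assume $c_{r'}$ lies on $\Lambda$ between $c_r$ and $u^kc_r$.

For (2) we return to $\Gamma$. Each of $\pi_u(Y_r)$ and $\pi_u(Y_{r'})$ has diameter at most $|u|+O(1)$, since it has bounded overlap with its translate by $u$. Take $y\in\pi_u(Y_r)$. Either $c_{r'}=u^kc_r$, or $d_{r'}(c_r,u^kc_r)\geq\theta-O(1)$. So $Y_{r'}$ passes near $[y,u^ky]$, which has length $k|u|+O(1)$. This proves (2).
\end{proof}

\section{Walls}\label{sec:walls}

We now prove Theorem~\ref{thm:step}(4). Assume $\Gamma$ has enough walls. Fix $L\geq1$ and a corresponding set $\W$. Let $\Theta$ be a large absolute constant. The bounds $O(1)$ below do not depend on $\Theta$, and no bound depends on $L$. By Lemma~\ref{lem:cubulated} we may apply Proposition~\ref{prop:color} with $\theta=\Theta/2$, and obtain $\Omega$.

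By (W3), $\diam\pi_r(W)=O(1)$ for all $W\in\W$ and $r\in\R$. So $W$ crosses all or none of the bi-infinite geodesics in $Y_r$. In the first case we say that $W$ \emph{crosses} $r$.

\begin{const}[Joining walls]
Form a graph with vertex set $\W\times\{+,-\}\times\Omega$. Whenever $W$ crosses $r$, add for each $\omega$ an edge labelled $r$ joining
\[(W,+,\omega)\quad\text{to}\quad(r^jW,-,\omega),\qquad\text{where }j=\big\lceil\omega(r)\Theta/|r|\big\rceil.\]
The \emph{connector} of this edge is a geodesic from $\pi_r(W)$ to $\pi_r(r^jW)$. Its length is $\omega(r)\Theta+O(1)$. A vertex whose wall crosses $r$ meets exactly one edge labelled $r$. The group $G$ acts on this graph. The walls at the vertices of a component are its \emph{pieces}, and $\widetilde W$ denotes their union.
\end{const}

\begin{lem}\label{lem:tree}
Each component is a tree with disjoint pieces, in which each label occurs at most once. A geodesic of $\Gamma$ between two points of $\widetilde W$ runs alternately along the pieces and the whole connectors of the corresponding path in this tree. In particular, $\widetilde W$ is an $O_\Theta(1)$-quasiconvex wall.
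\end{lem}

\begin{proof}
Consider a reduced path with walls $W_0,\ldots,W_l$ and labels $r_1,\ldots,r_l$. Then $r_a\neq r_{a+1}$, and $W_a$ meets both $Y_{r_a}$ and $Y_{r_{a+1}}$. So $\pi_{r_a}(Y_{r_{a+1}})$ is near $\pi_{r_a}(W_a)$. Likewise $\pi_{r_{a+1}}(Y_{r_a})$ is near $\pi_{r_{a+1}}(W_a)$, and so is at distance at least $\Theta-O(1)$ from $\pi_{r_{a+1}}(W_{a+1})$.

By (H2) and downward induction on $a$, the sets $W_b$ and $Y_{r_b}$ with $b>a$ project to $Y_{r_a}$ near $\pi_{r_a}(W_a)$. The error does not accumulate, since the conclusion of (H2) has a fixed constant. Symmetrically, the earlier sets project near the other end of the connector. The assertions now follow from (H1) and the quasiconvexity of the pieces.
\end{proof}

\begin{lem}\label{lem:shadow}
Let $\widetilde W$ come from a component with coloring $\omega$.
\begin{enumerate}
\item If $r$ is a label of the component, each point of $\pi_r(\widetilde W)$ is near one of the two ends of its connector. Otherwise $\diam\pi_r(\widetilde W)=O(1)$.
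\item $\diam\pi_v(\widetilde W)\leq m|v|+O_\Theta(1)$ for each loxodromic $v$ with $|v|\leq L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first statement was just proved. If $r$ is not a label, then $Y_r$ runs along each piece and each connector for a distance $O(1)$. It cannot run along a whole connector, so Lemma~\ref{lem:tree} gives the bound.

(2) We may replace $v$ by a root $u$ that is not a proper power. By (1) we may assume $u^{\pm1}\notin\R$. Let $x,y\in\widetilde W$, and let $\sigma$ be the part of $[x,y]$ running along $Y_u$.

Suppose $u\notin\U$. Then $\sigma$ runs along each connector for at most $\Theta/2+O(1)$. So apart from two end segments of length at most $\Theta$, it runs along a single piece. The bound follows from (W3).

Suppose $u\in\U$, and take $r,r'$ from Proposition~\ref{prop:color}. Conjugating both by a power of $u$ preserves their properties, since $\Omega$ is invariant. If $\sigma$ were much longer than $m|u|=(k+3)|u|$, we could thus place $\pi_u(Y_r\cup Y_{r'})$ deep inside $\sigma$. Then $d_r(x,y)=a_u(r)+O(1)\geq\Theta/2-O(1)$. By (1), $r$ is a label and $a_u(r)=\omega(r)\Theta+O(1)$. The same holds for $r'$. This is impossible, since $a_u(r)=a_u(r')+O(1)$ and $\omega(r)\neq\omega(r')$.
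\end{proof}

We now pass to the quotient. For each $r$, the number of pieces of $\widetilde W$ crossing $r$ is zero or two. So all but finitely many vertices of $Y_r$ lie on one side of $\widetilde W$. Put $c_r$ on that side. This defines a wall $\widehat W$ of $\hG$.

If the edge from $c_r$ to $y$ is in $\widehat W$, then both rays from $y$ along a geodesic of $Y_r$ meet $\widetilde W$. So $Y_r$ meets $\widetilde W$, and $d(y,\widetilde W)=O_\Theta(1)$. By Lemma~\ref{lem:shadow}(1), the vertices of $\widehat W$ form a $3\Theta$-small set. Let $\overline W$ be the image of $\widehat W$ in $\bG$.

\begin{lem}
The sets $\overline W$ form a $\bar G$-invariant family of $O_\Theta(1)$-quasiconvex walls, and each edge lies in finitely many of them.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:small}, each edge of $\hG$ lies in at most one $H$-translate of $\widehat W$. Given a path from $x$ to $y$, count modulo $2$ its edges that map into $\overline W$. The result $s(x,y)$ is the parity of the number of $H$-translates of $\widehat W$ separating $x$ from $y$. It is additive and $H$-invariant. So $h\mapsto s(x,hx)$ is a homomorphism $H\to\Z/2$ that does not depend on $x$. It vanishes on each generator $r^{n(r)}$, as we see by taking $x=c_r$. Every closed path of $\bG$ lifts to a path from some $x$ to some $hx$. So $\overline W$ is a wall.

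Quasiconvexity follows from Lemmas~\ref{lem:small} and \ref{lem:tree}. Local finiteness follows from (W1) and the finiteness of $\Omega$.
\end{proof}

\begin{lem}
Each bi-infinite geodesic $\bar\gamma$ of $\bG$ is crossed by some $\overline W$.
\end{lem}

\begin{proof}
{\bf Case 1: $\bar\gamma$ has an angle at least $\Theta/2$ at an apex $\bar c$.} Lift its two edges there to edges from $c=c_r$ to $y,z\in Y_r$, with $d(y,z)$ equal to this angle. By (W2), some $W$ crosses $r$. Translate it by a power of $r$ so that $\pi_r(W)$ is near the point of $[y,z]$ at distance $\Theta/4$ from $y$. Choose any $\omega$, and choose the sign so that the $r$-connector at $(W,\pm,\omega)$ passes over $y$. Consider the component of this vertex.

Each ray from $y$ along a geodesic of $Y_r$ has an odd number of edges in $\widetilde W$. So the edge $cy$ is in $\widehat W$. All edges of $\widehat W$ at $c$ end near the connector, whereas $z$ is at distance at least $\Theta/4-O(1)$ from it. Both $y$ and $z$ are at least that far from the ends of the connector. These angle bounds persist at $\bar c$: directly if $d(y,z)\leq10\Theta$, and by the triangle inequality otherwise.

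Let $x$ be an endpoint of an edge of $\widehat W$ that is not incident to $c$. By Lemma~\ref{lem:shadow}(1), a geodesic from $c$ to $x$ begins with an edge ending near an end of the connector. It maps to a geodesic by Lemma~\ref{lem:small}. By Lemma~\ref{lem:bgi}, every geodesic from a vertex of $\bar\gamma$ to $\bar x$ contains $\bar c$. Hence $\bar c\bar y$ is the only edge of $\bar\gamma$ in $\overline W$, and $\overline W$ crosses $\bar\gamma$.

{\bf Case 2: all angles of $\bar\gamma$ are less than $\Theta/2$.} Lift it to $\gamma$ with the same angles, and let $\gamma'$ be a geodesic of $\Gamma$ with the same ends. Then $\diam\pi_r(\gamma')\leq\Theta/2+O(1)$ for each $r$, so $\gamma'$ runs along no whole connector. Let $W$ cross $\gamma'$, and let $\widetilde W$ have $W$ as a piece.

A geodesic from a point of $W\cap\gamma'$ to another piece first runs along $W$ and then along a whole connector. It must leave $\gamma'$ before the end of that connector. So $\gamma'$ meets no other piece, and $\widetilde W$ has bounded projection to $\gamma'$. Thus $\widetilde W$ crosses $\gamma'$. The vertices of $\gamma$ and $\widehat W$ form an $O_\Theta(1)$-small set, so Lemma~\ref{lem:small} shows that $\overline W$ crosses $\bar\gamma$.
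\end{proof}

\begin{lem}
There is $\kappa=O_\Theta(1)$ such that $\diam\pi_{\bar v}(\overline W)\leq m|\bar v|+O_\Theta(1)$ for each $\bar v$ that is loxodromic on $\bG$ with $|\bar v|\leq L/\kappa$.
\end{lem}

\begin{proof}
Suppose the diameter exceeds $m|\bar v|+D$, with $D$ large. Let $\bar\alpha\subset Y_{\bar v}$ be a bi-infinite geodesic. A segment $\bar\sigma\subset\bar\alpha$ of length $m|\bar v|+D-O_\Theta(1)$ runs along the image of a geodesic of $\hG$ joining two vertices of $\widetilde W$. That geodesic has angles at most $3\Theta$.

All angles of $\bar\alpha$ are at most $4\Theta$. Indeed, by (P), an apex with a greater angle would have a $\langle\bar v\rangle$-translate deep inside $\bar\sigma$ with nearly the same angle. A second use of (P) rules this out.

Take $\alpha$ and $v$ from Lemma~\ref{lem:lift}. For suitable $\kappa$ we have $|v|\leq L$. Let $\sigma\subset\alpha$ lift $\bar\sigma$. By Lemmas~\ref{lem:small} and \ref{lem:parallel}, after translating $\widetilde W$ by an element of $H$, the ordinary vertices of $\sigma$ are within $d$-distance $O_\Theta(1)$ of both $\widetilde W$ and $Y_v$.

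Let $x,y$ be the first and last of these vertices, in the direction of translation of $v$. Since $\hat d(x,v^mx)\leq m|\bar v|+O(1)$, the point $v^mx$ is within $d$-distance $O_\Theta(1)$ of an ordinary vertex $z\in\sigma$ with $\hat d(z,y)\geq D-O_\Theta(1)$. Therefore
\[d(x,y)\geq d(x,z)+d(z,y)-O_\Theta(1)\geq m|v|+D-O_\Theta(1).\]
Lemma~\ref{lem:shadow}(2) now gives $D=O_\Theta(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}(4)]
Take $M$ larger than the constants $O_\Theta(1)$ of the last three lemmas. In $\Gamma'$ the walls $\overline W$ satisfy (W1)--(W3), with the same $m$ and with $L/(\kappa M)$ in place of $L$. Since $L$ was arbitrary, $\Gamma'$ has enough walls.
\end{proof}

The constants were chosen in the order $C,k,m,\Theta,M,\epsilon,T$. We now fix an integer $n_0\geq\max(3,T/\epsilon)$.

\section{Presentations by powers and branched complexes}

Let $F$ be the free group on $S$. Each proof below applies Theorem~\ref{thm:step} finitely many times, starting from the action of $F$ on its Cayley tree. Every group obtained in this way is hyperbolic and cubulated, by Lemma~\ref{lem:cubulated}. Empty relator families are allowed.

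\begin{proof}[Proof of Theorems~\ref{thm:odd} and \ref{thm:mixed}]
We define a quotient $Q$ of $G$, a subset $\mathcal P\subset Q$, and an exponent $\nu(g)\geq n_0$ for $g\in\mathcal P$.
\begin{itemize}
\item For Theorem~\ref{thm:odd}, let $Q$ be the largest quotient of $G$ without involutions. Let $\mathcal P$ be its set of elements of finite order, and let $\nu(g)$ be the least common multiple of $n$ and the order of $g$.
\item For Theorem~\ref{thm:mixed}, assume there is no dihedral subgroup as in the statement, and let $Q=G$. Let $\mathcal P$ be the set of elements of finite order at least $n_0$, and let $\nu(g)$ be the order of $g$.
\end{itemize}
In both cases $\mathcal P$ contains each $w_i$, and contains all roots of its elements.

We construct quotients $F=G_0\to G_1\to\cdots$, all mapping onto $Q$, with $1$-tame actions on graphs with enough walls, such that:
\begin{enumerate}
\item[$(\dagger)$] Each loxodromic $g\in G_j$ with image in $\mathcal P$ has $|g|\geq\epsilon$.
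\end{enumerate}
This holds for $G_0$. Consider the loxodromic $r\in G_j$ that are not proper powers, have image in $\mathcal P$, and have $|r|\leq1$. We claim $E(r)=\langle r\rangle$. Otherwise $E(r)$ is infinite dihedral. In the first case this is impossible, as all exponents used are odd, so $G_j$ has no involution by Lemma~\ref{lem:finite}. In the second case the image of $E(r)$ would be an excluded dihedral subgroup.

In particular $r$ is not conjugate to $r^{-1}$. So we may choose one element from each pair $\{r,r^{-1}\}$ in a conjugation-invariant way. With the exponents $\nu$, these form a relator family by $(\dagger)$. Let $G_{j+1}$ be the quotient.

An element of $G_{j+1}$ violating $(\dagger)$ would have a loxodromic lift of length at most $1$, by Theorem~\ref{thm:step}(3). That lift is a power of a member of the family, and so has finite order in $G_{j+1}$, a contradiction. Thus $(\dagger)$ persists.

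Lengths are at least halved at each step. So for large $j$, each $w_i$ has finite order in $G_j$. By Lemma~\ref{lem:finite}, $w_i$ is then trivial or conjugate to a power $r^t$ of a member $r$ of one of the families. Put $n_i=n$ in the first case. As $r^{tn_i}=1$ in $Q$, the definition of $\nu$ shows that $\nu(r)$ divides $tn_i$. Hence $w_i^{n_i}=1$ in $G_j$. So $G_j$ is a quotient of $G$ that maps onto $Q$, and in the first case it has no involution. Therefore $G_j=Q$.
\end{proof}

For Theorem~\ref{thm:aspherical} we do not know the torsion of the group in advance. Instead we control it by homology, and allow the relators to change.

\begin{proof}[Proof of Theorem~\ref{thm:aspherical}]
Collapsing a maximal tree, we may assume $X$ is the complex of $\langle S\mid w_1,\ldots,w_s\rangle$. Let $N$ be the kernel of $F\to\pi_1X$. By asphericity, $F/N$ is torsion-free and $N/[F,N]$ is free abelian on the $w_i$.

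Call a tuple $(u_1,\ldots,u_s)$ in $F$ \emph{admissible} if it is obtained from $(w_1,\ldots,w_s)$ by moves of the following kind: replace one $u_i$ by $u_i\rho$, where $\rho$ is in the normal closure of $\{u_j^{n_j}:j\neq i\}$. Each admissible tuple is a basis of $N/[F,N]$. Moreover $\langle S\mid u_1^{n_1},\ldots,u_s^{n_s}\rangle$ is the same quotient $\pi_1\dot X$ of $F$, and $u_i=w_i$ in it.

A move also preserves orbi-asphericity. Indeed, it changes the homological boundary of each 2-cell of type $i$ in $\mathcal K$ by a sum of boundaries of 2-cells of other types. So it does not change $H_2(\mathcal K)$, and $\mathcal K$ is simply-connected.

At each stage we have an admissible tuple $(u_i)$, a set $I$ of indices, and a $1$-tame action, with enough walls, of the orbi-aspherically presented group $G_I=\langle S\mid u_i^{n_i}:i\in I\rangle$. We require:
\begin{enumerate}
\item[$(\ddagger)$] If $(u'_i)$ is admissible and $u'_i=u_i$ for $i\in I$, then $|u'_i|\geq\epsilon$ for each $i\notin I$.
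\end{enumerate}
This holds initially, with $I=\emptyset$. Among admissible tuples agreeing with $(u_i)$ on $I$, choose one for which $J=\{i\notin I:|u_i|\leq1\}$ is as large as possible, and rename it $(u_i)$.

For $i\notin I$, the $i$-th coordinate on $N/[F,N]$ descends to a conjugation-invariant homomorphism $\chi_i$ from the image of $N$ in $G_I$ to $\Z$. It has $\chi_i(u_i)=1$ and $\chi_i(u_j)=0$ for $j\neq i$. So $u_i$ is loxodromic. The group $E(u_i)$ has finite image in $F/N$, and hence lies in the domain of $\chi_i$. It is cyclic or dihedral, so $\chi_i(u_i)=1$ forces $E(u_i)=\langle u_i\rangle$. The $\chi_i$ also show that the elements $u_i^{\pm1}$, for $i\notin I$, are pairwise nonconjugate. Hence the conjugates of the $u_i$ with $i\in J$, with exponents $n_i$, form a relator family. Apply Theorem~\ref{thm:step} to pass to $G_{I\cup J}$.

Suppose $(\ddagger)$ fails there, for a tuple $(u'_j)$ and an index $i\notin I\cup J$. As above, $u'_i$ is loxodromic in $G_{I\cup J}$. So it has a lift to $G_I$ of length at most $1$. This lift is represented by $u'_i\rho$, with $\rho$ in the normal closure of $\{u_j^{n_j}:j\in I\cup J\}$. Replacing $u'_i$ by $u'_i\rho$ is a move, and it contradicts the maximality of $J$. Thus $(\ddagger)$ persists.

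Lengths are at least halved at each step, so $I$ cannot remain equal to a proper subset forever. Eventually $G_I=\pi_1\dot X$. This group is therefore hyperbolic and cubulated, and its original presentation is orbi-aspherical. The contractible complex $\mathcal K$ has no two 2-cells with the same boundary cycle, so it is $\breve X$.
\end{proof}

\section{Examples containing flats}

The following two examples prove Theorem~\ref{thm:examples}.

\begin{exmp}[Squares]
Let $X$ be the complex of $\langle b,x\mid b,\ x^2bx^{-1}b\rangle$. It is simply-connected with Euler characteristic $1$, so it is contractible. Square both relators, and put $p=xb$ and $q=bpb$. Then
\[\pi_1\dot X=\langle b,p\mid b^2,\ (pqp^{-1}b)^2\rangle.\]
The subgroup $\langle p,q\rangle$ has index two, and its presentation is $\langle p,q\mid pqp^{-1}qpq^{-1}\rangle$. With $z_i=p^{-i}(pq)p^i$, this relator becomes $z_0z_2z_1^{-1}$. So the subgroup is the mapping torus of an automorphism of the free group on $z_0,z_1$. The square of any such automorphism fixes the conjugacy class of $[z_0,z_1]$. Hence $\pi_1\dot X$ contains $\Z^2$.

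This example falls in the case, a square over a group with involutions, that is excluded from the relative hyperbolicity theorem of \cite{KL}.
\end{exmp}

Finite 2-groups are the known difficulty in the Burnside problem for even exponents \cite{Iva}. Here they appear for odd exponents too, because a word $w_i$ may be a square.

\begin{exmp}[Involutions]
Let $n=2l+3\geq7$, and let
\[A=\langle u,\gamma\mid u^2,\ \gamma^n,\ [u,\gamma^iu\gamma^{-i}]\ \ (1\leq i\leq l)\rangle.\]
The elements $u_i=\gamma^iu\gamma^{-i}$ generate a right-angled Coxeter group whose noncommuting pairs of generators form an $n$-cycle. So $A$ contains $D_\infty\times D_\infty$. We embed $A$ in a group presented by $n$-th powers.

Embed $A$ in an existentially closed group $\Sigma$. This means that a finite system of equations and inequations over $\Sigma$ that is solvable in an overgroup is solvable in $\Sigma$. Let $P$ be the quotient of the free group on the set $\Sigma$ by all $w^n$ such that $w$ has order $n$ in $\Sigma$. Bars denote images under $P\to\Sigma$. Below, $U$ and $V$ denote finite elementary abelian 2-subgroups of $P$ that map injectively to $\Sigma$.

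\emph{Step 1: each involution $t\in\Sigma-\bar U$ centralizing $\bar U$ lifts to an involution centralizing $U$.} We induct on the rank of $U$. If $U$ is trivial, write $t=a^n$ with $a$ of order $2n$. The relation $(a^2)^n=1$ holds in $P$, so the word $a^n$ is the required lift.

Now let $U=U'\times\langle z\rangle$. There is an involution $t'\in\Sigma-\bar U'$ centralizing $\bar U'$ such that $\bar zt'$ has order $2n$ and $(\bar zt')^n=t$. To see this, amalgamate $\Sigma$ along $\langle\bar U,t\rangle$ with the product of $\bar U'$ and a dihedral group of order $4n$. Lift $t'$ to an involution $z'$ centralizing $U'$. Then $(zz')^{2n}=1$ in $P$, and $(zz')^n$ is the required lift.

\emph{Step 2: each automorphism of $V$ is induced by conjugation in $P$.} It suffices to treat a transvection. So let $V=U\times\langle z\rangle$ and $1\neq y\in U$. By a similar amalgam, with a dihedral group of order $8n$, there is an involution $t'\in\Sigma-\bar U$ centralizing $\bar U$ such that $\bar zt'$ has order $4n$ and $(\bar zt')^{2n}=\bar y$. Lift it to $z'$ by Step~1. Since $n$ is odd, the image of $y(zz')^2$ has order $n$. The corresponding relation of $P$ gives $(zz')^{2n}=y$. So $(zz')^n$ centralizes $U$ and conjugates $z$ to $yz$.

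\emph{Step 3: $A$ lifts to $P$.} By Step~1, lift $u_0,\ldots,u_l$ to commuting involutions $v_0,\ldots,v_l$. By Step~2, some $g_0\in P$ has $g_0v_ig_0^{-1}=v_{i+1}$ for $i<l$. Then $c=\bar g_0^{-1}\gamma$ centralizes $\bar U$, where $U=\langle v_0,\ldots,v_{l-1}\rangle$.

After adjoining a stable letter centralizing $\bar U$, the element $c$ is a product of two elements of infinite order centralizing $\bar U$. Amalgamating with two copies of $\bar U\times D_\infty$ writes $c$ as a product of four involutions that centralize $\bar U$ and lie outside it. So such involutions exist in $\Sigma$, and by Step~1, $c$ has a lift $\tilde c$ centralizing $U$. Now $g=g_0\tilde c$ lifts $\gamma$, so $g^n=1$. Also $g^iv_0g^{-i}=v_i$ for $i\leq l$. Thus $v_0$ and $g$ satisfy the relations of $A$.

These relations follow from finitely many relators $w_1^n,\ldots,w_s^n$ of $P$, in a finite set $S$ of generators. The composition $A\to\langle S\mid w_1^n,\ldots,w_s^n\rangle\to\Sigma$ is injective, and each $w_i$ has order $n$ in $\Sigma$. This is the required group.
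\end{exmp}

\begin{prob}
Let $X$ be a compact aspherical 2-complex. Is $\breve X$ contractible whenever each $n_i\geq2$? Is $\pi_1\dot X$ hyperbolic and cubulated whenever each $n_i\geq3$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{ABMNR} C.~Abbott, D.~Berlyne, G.~Mangioni, T.~Ng, A.~Rasmussen, \emph{Random quotients preserve acylindrical and hierarchical hyperbolicity}, arXiv:2507.16677.
\bibitem{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).
\bibitem{BDDKPS} M.~Bestvina, R.~Dickmann, G.~Domat, S.~Kwak, P.~Patel, E.~Stark, \emph{Free products from spinning and rotating families}, arXiv:2010.10735.
\bibitem{CM} M.~Clay, J.~Mangahas, \emph{Hyperbolic quotients of projection complexes}, Groups Geom. Dyn. 16 (2022); arXiv:2005.14232.
\bibitem{CMM} M.~Clay, J.~Mangahas, D.~Margalit, \emph{Right-angled Artin groups as normal subgroups of mapping class groups}, Compos. Math. 157 (2021).
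\bibitem{Cou} R.~Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. 24 (2014).
\bibitem{DHS} F.~Dahmani, M.~Hagen, A.~Sisto, \emph{Dehn filling Dehn twists}, Proc. Roy. Soc. Edinburgh Sect. A 151 (2021).
\bibitem{DG} T.~Delzant, M.~Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. 1 (2008).
\bibitem{GW} J.~Gaster, D.~T.~Wise, \emph{Bicollapsibility and groups with torsion}, arXiv:1810.12377.
\bibitem{GMW} A.~Gonz\'alez, T.~Mittal, A.~Wood, \emph{One-relator products of left-orderable groups}, arXiv:2611.33084.
\bibitem{HaW} F.~Haglund, D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{Hru} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).
\bibitem{HrW01} G.~C.~Hruska, D.~T.~Wise, \emph{Towers, ladders and the B.~B.~Newman spelling theorem}, J. Aust. Math. Soc. 71 (2001).
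\bibitem{HrW14} G.~C.~Hruska, D.~T.~Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).
\bibitem{Hue} J.~Huebschmann, \emph{Cohomology theory of aspherical groups and of small cancellation groups}, J. Pure Appl. Algebra 14 (1979).
\bibitem{Iva} S.~V.~Ivanov, \emph{The free Burnside groups of sufficiently large exponents}, Internat. J. Algebra Comput. 4 (1994).
\bibitem{KR} I.~Kapovich, K.~Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. 8 (2014).
\bibitem{KL} A.~A.~Klyachko, D.~E.~Lurye, \emph{Relative hyperbolicity and similar properties of one-generator one-relator relative presentations with powered unimodular relator}, arXiv:1010.4220.
\bibitem{LW} J.~Lauer, D.~T.~Wise, \emph{Cubulating one-relator groups with torsion}, Math. Proc. Cambridge Philos. Soc. 155 (2013).
\bibitem{MW} E.~Mart\'inez-Pedroza, D.~T.~Wise, \emph{Relative quasiconvexity using fine hyperbolic graphs}, Algebr. Geom. Topol. 11 (2011).
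\bibitem{New} B.~B.~Newman, \emph{Some results on one-relator groups}, Bull. Amer. Math. Soc. 74 (1968).
\bibitem{NA} P.~S.~Novikov, S.~I.~Adian, \emph{Infinite periodic groups I--III}, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968).
\bibitem{Ols} A.~Yu.~Ol'shanskii, \emph{Geometry of defining relations in groups}, Kluwer, 1991.
\bibitem{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, github.com/openai/math.
\bibitem{Osa} D.~Osajda, \emph{Group cubization}, with an appendix by M.~Pichot, Duke Math. J. 167 (2018).
\bibitem{Sag} M.~Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997).
\bibitem{Stu} B.~Stucky, \emph{Cubulating one-relator products with torsion}, arXiv:1812.09588.
\bibitem{TS} N.~Ta Shma, \emph{Cycle counting and character expectations using alternating structures}, arXiv:2608.27593.
\bibitem{Wis04} D.~T.~Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).
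\bibitem{Wis21} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton, 2021.

\end{thebibliography}

\end{document}
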